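# Burgess's exponent 1/4 for every modulus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Burgess proved that a nonprincipal character modulo $q$ has cancellation on every interval of length $q^{1/4+\varepsilon}$ if $q$ is cubefree, and of length $q^{1/3+\varepsilon}$ in general. We obtain the exponent $1/4$ for every modulus. For primitive characters we allow an arbitrary real polynomial phase. For $q=p^3$, the case responsible for the exponent $1/3$, we reach length $q^{1/6+\varepsilon}$.

## 1. Introduction

Throughout, $I$ is an arbitrary set of $N$ consecutive integers, and $e(x)=e^{2\pi ix}$.

### Previous results

For a primitive character $\chi$ modulo $q$, Burgess [2, 3] proved

$$\sum_{n\in I}\chi(n)\ll N^{1-1/r}q^{(r+1)/4r^2+o(1)} \tag{1}$$

for all $r$ when $q$ is cubefree, and for $r\le3$ when $q$ is arbitrary. This gives cancellation for $N\ge q^{1/4+\varepsilon}$ and $N\ge q^{1/3+\varepsilon}$ respectively.

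Reaching the first range without the cubefree hypothesis is a longstanding problem; see [10] for its history. Improving a result of Norton, Kerr [10] proved (1) for all $q$ and $r$ with the extra factor $c^{(r-1)/4r^2-1/32r^3}$, where $c$ is the cubefull part of $q$. For cubefull $q$ this does not lower the exponent $1/3$. Stronger results hold when all prime factors of $q$ are small (see [4] and its references), but these do not help for $q=p^3$.

For the mixed sums $\sum\chi(n)e(F(n))$, Burgess-type bounds were obtained by Enflo, Chang, and Heath-Brown and Pierce for prime moduli (see [8]), and by Kerr [9] for squarefree moduli.

For initial intervals, the recent zero-free half-plane of OpenAI [13] gives $\sum_{n\le X}\chi(n)\ll X^{7/8}q^{o(1)}$; see [11]. Applied to an interval $(M,M+N]$, this estimate is trivial once $M>N^{8/7}$, and it does not cover polynomial phases. To our knowledge, $1/3$ has remained the best exponent valid for all moduli and all intervals.

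### New results

**Theorem 1.** For every $d\ge0$ there is $c_d>0$ with the following property. Let $0<\varepsilon\le1/8$, let $\chi$ be a primitive character to any modulus $q$, and let $F\in\mathbb R[X]$ have degree at most $d$. If $N\ge q^{1/4+\varepsilon}$, then

$$\sum_{n\in I}\chi(n)e(F(n))\ll_{d,\varepsilon}Nq^{-c_d\varepsilon^2}.$$

**Corollary 2.** There is an absolute $c>0$ such that, for $0<\varepsilon\le1/8$, every nonprincipal character $\chi$ to any modulus $q$, and $N\ge q^{1/4+\varepsilon}$,

$$\sum_{n\in I}\chi(n)\ll_\varepsilon Nq^{-c\varepsilon^2}.$$

**Theorem 3.** There is an absolute $c>0$ such that, for $0<\varepsilon\le1/8$, every prime $p$, every primitive $\chi$ modulo $p^3$, and $N\ge p^{1/2+\varepsilon}$,

$$\sum_{n\in I}\chi(n)\ll_\varepsilon Np^{-c\varepsilon^2}.$$

Optimising (1) over $r$ also gives a saving exponent of order $\varepsilon^2$. We do not prove (1) itself, with its exact exponent, for $r\ge4$.

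### Method

The starting point is Kerr's treatment of mixed sums [9], which generalises an idea of Chamizo. After the shift $n\mapsto n+uv$ with $v\le V$, one takes a supremum over all polynomial phases in $v$. This supremum can be replaced by a mean value at the cost of a factor $V^{d(d+1)/2}$, whose exponent is independent of the moment used. We apply this to the modulus itself. By Postnikov's principle, a factor $p^\alpha$ of $q$ with $\alpha\ge4$ contributes only a polynomial phase on progressions modulo $p^{\lfloor\alpha/4\rfloor}$.

This leaves the exact cubes $p^3$. There Burgess's complete sums can lose a factor $p^{1/2}$ when the graphs of two functions $\sum_i1/(X+v_i)$ are tangent modulo $p$. We show by the polynomial method that tangencies are rare once a small set of pairs (point, function) is discarded. That set is removed before the moment is expanded.

Lifting tangencies to three-space and applying Dvir's polynomial method is an idea of Ellenberg, Solymosi and Zahl [5]. Counting solutions of the resulting differential equation is familiar from the list decoding of multiplicity codes [6, 12]. We prove everything we need from these methods.

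### Notation and standard facts

We write $[V]=\{1,\dots,V\}$, and $\bar u$ for a modular inverse. The symbols $\mathbb E$ and $\mathbb P$ refer to independent uniform variables unless stated otherwise. Implied constants may depend on $d,\varepsilon,r$. The notation $X\ll q^{o(1)}Y$ means $X\ll_\eta q^\eta Y$ for every $\eta>0$. We use $\tau(q),C^{\omega(q)}\ll q^{o(1)}$, and we may assume that $q$ is large.

We use Weil's bounds in two forms.

* **(W1)** If $\chi$ modulo $p$ has order $s>1$, and $f\in\mathbb F_p[X]$ has $n$ distinct roots in $\overline{\mathbb F}_p$ and is not a constant times an $s$-th power, then $|\sum_x\chi(f(x))|\le(n-1)\sqrt p$. See [14, Theorem 2C′].
* **(W2)** If $R\in\mathbb F_p(X)$ has numerator and denominator of degree at most $n$, and has a pole of order prime to $p$, then $\sum_xe(R(x)/p)\ll_n\sqrt p$, the poles being omitted. See [1].

Let $\chi$ be primitive modulo $p^\alpha$. For $1\le\beta\le\alpha/2$ there is $c$ prime to $p$ with

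$$\chi(1+p^{\alpha-\beta}x)=e(cx/p^\beta). \tag{2}$$

If $\alpha=3$ and $p$ is odd, there is $c$ prime to $p$ with

$$\chi(1+px)=e\big(c(x-\bar2px^2)/p^2\big). \tag{3}$$

Indeed, $1+p^{\alpha-\beta}x\mapsto x$ and $1+px\mapsto x-\bar2px^2$ are group isomorphisms onto $\mathbb Z/p^\beta$ and $\mathbb Z/p^2$ respectively. Primitivity gives $p\nmid c$.

## 2. Tangencies

For $\mathbf v=(v_1,\dots,v_r)$ put

$$L_{\mathbf v}(X)=\prod_{i=1}^r(X+v_i),\qquad g_{\mathbf v}(X)=\sum_{i=1}^r\frac1{X+v_i}.$$

For $\lambda\in\mathbb F_p$ define, with the convention $0^{-1}=0$,

$$J_p(\lambda,\mathbf v)=\Big(\sum_i(\lambda+v_i)^{-1},\ -\sum_i(\lambda+v_i)^{-2}\Big)\in\mathbb F_p^2.$$

This equals $(g_{\mathbf v}(\lambda),g'_{\mathbf v}(\lambda))$ when $L_{\mathbf v}(\lambda)\ne0$. For squarefree $m$, a residue $\lambda$ modulo $m$, and $\mathbf v\in[V]^r$, put $J_m=(J_p)_{p\mid m}$ and

$$f_m(\lambda,\mathbf v)=m^2\,\mathbb P_{\mathbf w\in[V]^r}\big(J_m(\lambda,\mathbf w)=J_m(\lambda,\mathbf v)\big).$$

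If $J_m(\lambda,\cdot)$ were perfectly equidistributed, $f_m$ would equal $1$.

**Proposition 4.** If $m$ is squarefree and $V^r\ge m^9$, then

$$\mathbb E_{\lambda\bmod m}\,\mathbb E_{\mathbf v\in[V]^r}\,f_m(\lambda,\mathbf v)^{1/4}\ll_r m^{o(1)}V^{1/2}.$$

We first prove two lemmas for a single prime.

**Lemma 5.** Let $P\in\mathbb F_p[X,Y,Z]$ be nonzero, of total degree at most $\ell$. Suppose that $p>2r$ and $p>r+(2r+1)\ell$.

(a) If $P(X,g_{\mathbf v},g'_{\mathbf v})$ is a nonzero rational function, it has at most $(2r+1)\ell$ zeros $\lambda$ with $L_{\mathbf v}(\lambda)\neq0$.

(b) It is the zero function for at most $r!\,p^4$ tuples $\mathbf v\in\mathbb F_p^r$.

*Proof.* (a) Multiplying any of $1,X,g_{\mathbf v},g_{\mathbf v}'$ by $L_{\mathbf v}^2$ gives a polynomial of degree at most $2r+1$. So $L_{\mathbf v}^{2\ell}P(X,g_{\mathbf v},g_{\mathbf v}')$ is a polynomial of degree at most $(2r+1)\ell$.

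(b) Since $p>r$, the poles and residues of $g_{\mathbf v}$ determine $\mathbf v$ up to order. It therefore suffices to show that at most $p^4$ functions $g=g_{\mathbf v}$ satisfy $P(X,g,g')=0$.

Let $k=\deg_ZP<p$ and $P_j=\partial_Z^jP$. Then $P_k$ is a nonzero polynomial in $X,Y$, so at most $\ell$ functions satisfy $P_k(X,g)=0$. For any other solution $g$ there is $j<k$ with

$$P_j(X,g,g')=0,\qquad P_{j+1}(X,g,g')\ne0.$$

By (a), there is $\lambda\in\mathbb F_p$, not a pole of $g$, with $P_{j+1}(\lambda,g(\lambda),g'(\lambda))\ne0$. Assign to $g$ the quadruple $(j,\lambda,g(\lambda),g'(\lambda))$.

Suppose that distinct $g,\tilde g$ receive the same quadruple. Then $h=g-\tilde g$ vanishes at $\lambda$ to some order $s$ with $2\le s<2r<p$. Hence $h'$ vanishes there to order exactly $s-1$. Taking divided differences gives

$$0=P_j(X,g,g')-P_j(X,\tilde g,\tilde g')=Ah+Bh',$$

where $A,B$ are regular at $\lambda$ and $B(\lambda)=P_{j+1}(\lambda,g(\lambda),g'(\lambda))\ne0$. The two terms on the right have different orders at $\lambda$, a contradiction. So there are at most $\ell+\ell p^3\le p^4$ solutions. ∎

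**Lemma 6.** Let $p$ be any prime, and let $\phi:\mathbb F_p^3\to[0,\infty)$ have mean $1$. There is a set $\mathcal T\subseteq\mathbb F_p^r$ with $|\mathcal T|\le r!\,p^5$ such that

$$\mathbb E_{\lambda\in\mathbb F_p}\,\phi(\lambda,J_p(\lambda,\mathbf v))^{1/4}\le\begin{cases}80r,&\mathbf v\notin\mathcal T,\\ p^{1/2},&\mathbf v\in\mathcal T.\end{cases}$$

*Proof.* For every $\mathbf v$ we have $\mathbb E_\lambda\phi(\lambda,J_p(\lambda,\mathbf v))\le p^2$. Jensen's inequality gives the second bound.

For $k\ge0$ let $E_k=\{\phi>8^k\}$, so that $|E_k|\le p^3/8^k$. Suppose that $7r<2^k\le p$, and put $\ell=\lfloor2p/2^k\rfloor$. There are more than $(\ell+1)^3/6>|E_k|$ monomials in three variables of degree at most $\ell$. Hence some nonzero polynomial of degree at most $\ell$ vanishes on $E_k$. Also

$$r+(2r+1)\ell\le 7rp/2^k<p.$$

By Lemma 5, all but at most $r!\,p^4$ tuples $\mathbf v$ satisfy

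$$\mathbb P_\lambda\big((\lambda,J_p(\lambda,\mathbf v))\in E_k\big)\le7r/2^k. \tag{4}$$

Let $\mathcal T$ be the union of these exceptional sets over the at most $p$ relevant values of $k$. Inequality (4) is trivial if $2^k\le7r$, and $E_k$ is empty if $2^k>p$. So for $\mathbf v\notin\mathcal T$ it holds for all $k$, and the mean in the lemma is at most

$$1+7r\sum_{k\ge0}8^{(k+1)/4}2^{-k}\le80r.\qquad∎$$

*Proof of Proposition 4.* Write $m=p_1\cdots p_s$. Let $\nu$ be the distribution of

$$x(\lambda,\mathbf v)=(x_1,\dots,x_s),\qquad x_i=(\lambda\bmod p_i,\ J_{p_i}(\lambda,\mathbf v))\in\mathbb F_{p_i}^3.$$

Then $f_m(\lambda,\mathbf v)=m^3\nu(x(\lambda,\mathbf v))$. Write $x_{<i}=(x_1,\dots,x_{i-1})$ and factor

$$m^3\nu(x)=\prod_{i=1}^s\phi_i(x_i\mid x_{<i}).$$

Here $\phi_i$ is $p_i^3$ times the conditional probability of $x_i$ given $x_{<i}$, and we set $\phi_i=1$ if $x_{<i}$ has probability zero. Each function $\phi_i(\cdot\mid x_{<i})$ has mean $1$, so Lemma 6 attaches to it a set $\mathcal T_i(x_{<i})$.

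Let $t(x,\mathbf v)$ be the product of those $p_i$ for which $\mathbf v\bmod p_i$ lies in $\mathcal T_i(x_{<i})$. We claim that, for every fixed $\mathbf v$,

$$\mathbb E_\lambda\,\frac{f_m(\lambda,\mathbf v)^{1/4}}{t(x(\lambda,\mathbf v),\mathbf v)^{1/2}}\le(80r)^s. \tag{5}$$

The quotient is a product of $s$ factors. The $i$-th factor is $\phi_i(x_i\mid x_{<i})^{1/4}$, divided by $p_i^{1/2}$ if $\mathbf v\bmod p_i\in\mathcal T_i(x_{<i})$. It depends only on $\lambda$ modulo $p_1,\dots,p_i$. When the first $i-1$ of these residues are fixed, its mean over the last one is at most $80r$, by Lemma 6. Averaging successively modulo $p_s,p_{s-1},\dots,p_1$ proves (5).

Call $\mathbf v\in[V]^r$ *exceptional* if $t(x,\mathbf v)\ge V$ for some $x\in\prod_i\mathbb F_{p_i}^3$. There are $m^3$ choices of $x$, and at most $2^s$ choices of the value $t\ge V$. Given these, $\mathbf v$ lies in one of at most $(r!)^sm^5$ classes modulo $t$. Each class contains at most one point of $[V]^r$. So at most $(2\,r!)^sm^8$ tuples are exceptional.

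In (5), use $t<V$ for nonexceptional tuples and $t\le m$ for exceptional ones. This gives

$$\mathbb E f_m^{1/4}\le(80r)^s\big(V^{1/2}+(2\,r!)^sm^{17/2}V^{-r}\big)\ll m^{o(1)}V^{1/2}.\qquad∎$$

## 3. A substitute for Burgess's moment bound

In this section and the next, $\chi$ is primitive modulo a fourth-power-free $q$. Write $q=ab^3$, with $a$ cubefree, $b$ squarefree and $(a,b)=1$. Put $D=d(d+1)/2$ and

$$M(\lambda)=\sup_{\boldsymbol\theta\in\mathbb R^d}\Big|\mathbb E_{v\in[V]}\,\chi(\lambda+v)e(\theta_1v+\dots+\theta_dv^d)\Big|.$$

**Proposition 7.** Suppose that $V\ge2$ and $V^r\ge q^3$. There are functions $G:\mathbb Z/q\to[0,\infty)$ and $B:\mathbb Z/b\to[0,1]$ such that $M(\lambda)^r\le G(\lambda)+B(\lambda)$ and

$$\sum_{\lambda\bmod q}G(\lambda)^2\ll q^{1/2+o(1)}V^{D+7},\qquad \mathbb E_{\lambda\bmod b}B(\lambda)\ll q^{o(1)}V^{-1}.$$

For $\mathbf v,\mathbf w\in[V]^r$, let $K=K(\mathbf v,\mathbf w)$ be the product of the primes $p\mid q$ such that no class modulo $p$ contains exactly one of the $2r$ entries of $(\mathbf v,\mathbf w)$.

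**Lemma 8.** For $V\ge2$ we have $\mathbb P(K\ge V)\ll q^{o(1)}V^{-r}$.

*Proof.* Call the entries $z_1,\dots,z_{2r}$. Let $K_i$ be the product of the primes $p\mid K$ such that $z_i\equiv z_j\pmod p$ for some $j<i$. For $p\mid K$ the entries occupy at most $r$ classes modulo $p$, so $\prod_iK_i\ge K^r$.

Fix the values of $K\ge V$ and of all the $K_i$; there are at most $\tau(q)^{2r+1}$ choices. Put $\sigma=\log V/\log K\le1$. Given the earlier entries, $z_i$ must lie in one of at most $(2r)^{\omega(q)}$ classes modulo $K_i$. Each class has probability at most $2/\min(K_i,V)\le2K_i^{-\sigma}$. The product over $i$ is $\ll q^{o(1)}K^{-r\sigma}=q^{o(1)}V^{-r}$. ∎

*Proof of Proposition 7.*

**Step 1: truncation.** Let $\gamma(\lambda,\mathbf v)=1$ if $f_m(\lambda,\mathbf v)\le V^6$ for every $m\mid b$, and let $\gamma(\lambda,\mathbf v)=0$ otherwise. This depends on $\lambda$ only modulo $b$. Put $B(\lambda)=\mathbb E_{\mathbf v}(1-\gamma(\lambda,\mathbf v))$. Proposition 4 and Markov's inequality give $\mathbb EB\ll q^{o(1)}V^{1/2-3/2}$, as required.

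Put $\mathbf s(\mathbf v)=(\sum_iv_i^j)_{1\le j\le d}$ and

$$G(\lambda,\boldsymbol\theta)=\mathbb E_{\mathbf v}\,\gamma(\lambda,\mathbf v)\chi(L_{\mathbf v}(\lambda))e(\boldsymbol\theta\cdot\mathbf s(\mathbf v)),\qquad G(\lambda)=\sup_{\boldsymbol\theta}|G(\lambda,\boldsymbol\theta)|.$$

Expanding the $r$-th power gives $M^r\le G+B$.

**Step 2: removing the supremum.** This is the step from [9], in an $L^2$ form. The trigonometric polynomial $G(\lambda,\cdot)$ has at most $r^dV^D$ frequencies. By Cauchy–Schwarz and Parseval,

$$G(\lambda)^2\le r^dV^D\int_{[0,1]^d}|G(\lambda,\boldsymbol\theta)|^2\,d\boldsymbol\theta.$$

Expanding the square gives

$$\sum_\lambda G(\lambda)^2\ll V^D\,\mathbb E_{\mathbf v,\mathbf w}|S(\mathbf v,\mathbf w)|, \tag{6}$$

where

$$S(\mathbf v,\mathbf w)=\sum_{\lambda\bmod q}\gamma(\lambda,\mathbf v)\gamma(\lambda,\mathbf w)\chi(L_{\mathbf v}(\lambda))\overline{\chi(L_{\mathbf w}(\lambda))}.$$

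**Step 3: local sums.** Fix $\mathbf v,\mathbf w$ and put $A=g_{\mathbf v}-g_{\mathbf w}$. Write $\chi=\prod_p\chi_p$ and $\Psi_p(\lambda)=\chi_p(L_{\mathbf v}(\lambda))\overline{\chi_p(L_{\mathbf w}(\lambda))}$. Let

$$\mathcal Z_p=\{\lambda\in\mathbb F_p:\ L_{\mathbf v}(\lambda)L_{\mathbf w}(\lambda)\ne0,\ A(\lambda)=0\}.$$

If $p\nmid K$, then $A$ has a pole modulo $p$ and so is nonzero. Hence $|\mathcal Z_p|\le2r(K,p)$ for every $p\mid q$.

If $p\,\|\,q$, then $p$ is odd. When $p\nmid K$, the polynomial $L_{\mathbf v}L_{\mathbf w}^{p-2}$ has a root of multiplicity $1$ or $p-2$, so (W1) applies. Thus in all cases $|\sum_{\lambda\bmod p}\Psi_p(\lambda)|\le2r\sqrt p\,(K,p)$.

If $p^2\,\|\,q$ and $\Psi_p(\lambda)\ne0$, then (2) gives $\Psi_p(\lambda+pt)=\Psi_p(\lambda)e(ctA(\lambda)/p)$. Thus $|\sum_{\lambda\bmod p^2}\Psi_p(\lambda)|\le p|\mathcal Z_p|\le2rp\,(K,p)$.

If $p^3\,\|\,q$, we claim that

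$$\Big|\sum_{t\bmod p^2}\Psi_p(\lambda+pt)\Big|\le\begin{cases}p^2&\text{if }J_p(\lambda,\mathbf v)=J_p(\lambda,\mathbf w),\\ p^{3/2}\,\mathbf 1_{\lambda\in\mathcal Z_p}&\text{otherwise.}\end{cases} \tag{7}$$

The first bound is trivial, and we may assume $\Psi_p(\lambda)\ne0$. If $p=2$, all the $\lambda+v_i$ and $\lambda+w_i$ are then odd, so we are in the first case. If $p$ is odd, (3) gives

$$\Psi_p(\lambda+pt)=\Psi_p(\lambda)\,e\Big(\frac{c\,(tA(\lambda)+\bar2pt^2A'(\lambda))}{p^2}\Big).$$

The substitution $t\mapsto t+p$ shows that the sum vanishes unless $p\mid A(\lambda)$. If $p\mid A(\lambda)$ and the two values of $J_p$ differ, then $p\nmid A'(\lambda)$. The sum is then $p\Psi_p(\lambda)$ times a quadratic Gauss sum modulo $p$. This proves (7).

**Step 4: averaging.** For $m\mid b$ let

$$X_m(\mathbf v,\mathbf w)=\#\{\lambda\bmod m:\ J_m(\lambda,\mathbf v)=J_m(\lambda,\mathbf w),\ f_m(\lambda,\mathbf v)\le V^6\}.$$

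By the definition of $f_m$, we have $\mathbb E_{\mathbf w}X_m\le m\cdot V^6/m^2=V^6/m$ for every $\mathbf v$.

By the Chinese remainder theorem, $S(\mathbf v,\mathbf w)$ is the product of a complete sum modulo $a$ and a sum modulo $b^3$ containing the weights $\gamma$. Split the latter into classes modulo $b$, on which the weights are constant, and apply (7). Sort the classes by the product $m$ of the primes for which the first case of (7) occurs. We obtain

$$|S(\mathbf v,\mathbf w)|\le(2r)^{\omega(a)}a^{1/2}(K,a)\cdot b^{3/2}\sum_{m\mid b}m^{1/2}X_m\prod_{p\mid b/m}|\mathcal Z_p|\ll q^{1/2+o(1)}K\sum_{m\mid b}m^{1/2}X_m.$$

Use this when $K<V$, and use $|S|\le q$ with Lemma 8 otherwise. Then

$$\mathbb E|S|\ll q^{1/2+o(1)}V^7\sum_{m\mid b}m^{-1/2}+q^{1+o(1)}V^{-r}\ll q^{1/2+o(1)}V^7.$$

Together with (6), this proves the proposition. ∎

## 4. Fourth-power-free moduli

The following count is standard.

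**Lemma 9.** Let $1\le U\le N$ and $m\ge1$. Let $\nu(\lambda)$ count the pairs $(n,u)\in I\times[U]$ with $(u,m)=1$ and $n\equiv\lambda u\pmod m$. Then

$$\sum_{\lambda\bmod m}\nu(\lambda)^2\ll N^{o(1)}NU\,(1+NU/m).$$

*Proof.* The sum counts solutions of $nu'\equiv n'u\pmod m$. For each pair $u,u'$ admitting a solution, subtract one fixed solution from all of them. It then suffices to count solutions of $xu'\equiv x'u$ with $|x|,|x'|<N$.

Those with $x'=0$ have $m\mid x$, and number $O(U^2(1+N/m))$. For the others, choose $(x,u')$ in $O(NU)$ ways and the nonzero integer $x'u$ in $O(1+NU/m)$ ways, and apply the divisor bound. ∎

**Proposition 10.** For fourth-power-free $q$, Theorem 1 holds with $c_d=1/(2(D+10)^2)$.

*Proof.* By subdividing $I$ we may assume $N\asymp q^{1/4+\varepsilon}$. Put

$$V=\lceil q^{2\varepsilon/(D+10)}\rceil,\qquad r=\Big\lceil\frac{3(D+10)}{2\varepsilon}\Big\rceil,\qquad U=\lfloor N/V^2\rfloor.$$

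Then $V^r\ge q^3$, $U\gg q^{1/4}$ and $NU\asymp q^{1/2}V^{D+8}$. In particular $b\ll NU\ll q$. Let $\mathcal U=\{u\in[U]:(u,q)=1\}$. By inclusion–exclusion, $U\ll q^{o(1)}|\mathcal U|$.

Shifting $I$ by $uv$, with $u\in\mathcal U$ and $v\in[V]$, changes the sum by $O(N/V)$. Since $F(n+uv)$ is a polynomial in $v$ of degree at most $d$,

$$\big|\mathbb E_{n\in I}\chi(n)e(F(n))\big|\le\mathbb E_{n\in I,\,u\in\mathcal U}M(n\bar u)+O(1/V).$$

Apply Cauchy–Schwarz, Lemma 9 with $m=q$ and with $m=b$, and Proposition 7. This gives

$$\mathbb E_{n,u}G(n\bar u)\ll q^{o(1)}\Big(\frac{q^{1/2}V^{D+7}}{NU}\Big)^{1/2}\ll q^{o(1)}V^{-1/2},$$

$$\mathbb E_{n,u}B(n\bar u)\ll q^{o(1)}\big(\mathbb E_{\lambda\bmod b}B(\lambda)^2\big)^{1/2}\ll q^{o(1)}V^{-1/2}.$$

By Hölder's inequality, $\mathbb E_{n,u}M(n\bar u)\ll q^{o(1)}V^{-1/2r}$. The result follows because $r<2(D+10)/\varepsilon$. ∎

## 5. Arbitrary moduli

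Write $\Delta_y\varphi(n)=\varphi(n+y)\overline{\varphi(n)}$. The next lemma is a form of Postnikov's formula that is valid at every prime.

**Lemma 11.** Let $\chi_p$ be a character modulo a power of $p$. Suppose that $p\nmid n$, and that $p^{e_i}\mid y_i$ with $e_i\ge1$ for $1\le i\le j$. Then $\Delta_{y_1}\cdots\Delta_{y_j}\chi_p(n)=\chi_p(R)$ for a $p$-adic unit $R$ satisfying

$$R\equiv1+(-1)^{j-1}(j-1)!\,y_1\cdots y_j\,n^{-j}\pmod{p^{e_1+\dots+e_j+\min_ie_i}}.$$

*Proof.* Put $z_i=y_i/n$ and

$$R=\prod_{S\subseteq[j]}\Big(1+\sum_{i\in S}z_i\Big)^{(-1)^{j-|S|}}.$$

As a formal power series, $R$ has integer coefficients and equals $1$ when any $z_i$ is zero. So $z_1\cdots z_j$ divides $R-1$. The coefficient of $z_1\cdots z_j$ in $R$ therefore equals its coefficient in $\log R$, which is $(-1)^{j-1}(j-1)!$. Every other monomial of $R-1$ is a proper multiple of $z_1\cdots z_j$. The series for $R$ converges $p$-adically at $z_i=y_i/n$, and the claim follows. ∎

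*Proof of Theorem 1.* Write $q=Qh$, where $h$ is the product of the $p^\alpha\,\|\,q$ with $\alpha\ge4$. Correspondingly $\chi=\chi_Q\chi_h$.

**Case 1: $Q\ge q^\varepsilon$.** Put $\rho=\prod_{p^\alpha\|h}p^{\lfloor\alpha/4\rfloor}\le h^{1/4}$. Split $I$ into progressions $n=n_0+\rho t$. Only those with $(n_0,h)=1$ contribute.

Since $7\lfloor\alpha/4\rfloor\ge\alpha$, Lemma 11 shows that the seventh multiplicative difference of $t\mapsto\chi_h(n_0+\rho t)$ is identically $1$. By Newton's interpolation formula in $\mathbb R/\mathbb Z$, this function equals $e(P(t))$ for a real polynomial $P$ of degree at most $6$. Also

$$\chi_Q(n_0+\rho t)=\chi_Q(\rho)\chi_Q(t+n_0\bar\rho).$$

Each progression thus gives a mixed sum modulo $Q$, of degree at most $\max(d,6)$, over an interval of length at least $\lfloor N/\rho\rfloor\ge Q^{1/4}q^{\varepsilon/2}$.

Write $Q=q^\sigma$, so that $\varepsilon\le\sigma\le1$. Let $\varepsilon'$ be the largest power of $1/2$ not exceeding $\min(\varepsilon/(2\sigma),1/8)$. It lies in a finite set depending only on $\varepsilon$, and $\sigma\varepsilon'^2\ge\varepsilon^2/32$. Proposition 10, applied with $Q$ and $\varepsilon'$, proves the theorem in this case.

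**Case 2: $Q<q^\varepsilon$.** Here we use the $q$-analogue of van der Corput's method, which goes back to Heath-Brown [7]. Put $k=\max(7,d+1)$. For each $p^\alpha\,\|\,h$, write $\alpha=\beta+e_1+\dots+e_k$ as follows.

* If $\alpha\le k$, take $\beta=1$, take $e_i=1$ for $i<\alpha$, and take $e_i=0$ for $i\ge\alpha$.
* If $\alpha>k$, take $\beta=\lfloor\alpha/(k+1)\rfloor$, and take each $e_i$ to be $\lfloor\alpha/(k+1)\rfloor$ or $\lceil\alpha/(k+1)\rceil$.

All these exponents are at most $\alpha/4$. Define

$$m=\prod_{p\mid h}p^{\beta},\qquad\rho_i=Q\prod_{p\mid h}p^{e_i},\qquad H=\big\lceil q^{\varepsilon/(k2^{k+3})}\big\rceil.$$

We have $m\ge h^{1/(2k+2)}\ge q^{1/(4k)}$ and $Qh^{1/4}\le Nq^{-\varepsilon/4}$. Hence

$$H^{k+2^k+2}\ll m,\qquad \rho_i\ll N/H^2,\qquad Qm\ll N/H^2. \tag{8}$$

Let $t_1,\dots,t_k$ be independent, each distributed as the difference of two independent uniform elements of $[H]$. Thus $|t_i|<H$, and each value has probability at most $1/H$. For any function with $|\varphi|\le1$, shifting by $\rho_ix$ with $x\in[H]$ and applying Cauchy–Schwarz gives

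$$|\mathbb E_{n\in I}\varphi(n)|^2\le\mathbb E_{t_i}|\mathbb E_{n\in I}\Delta_{\rho_it_i}\varphi(n)|+O(1/H).$$

Iterate this $k$ times. Since $k>d$, the phase $F$ disappears, and

$$|\mathbb E_{n\in I}\chi(n)e(F(n))|^{2^k}\le\mathbb E_{\mathbf t}\big|\mathbb E_{n\in I}\Delta_{\rho_1t_1}\cdots\Delta_{\rho_kt_k}\chi(n)\big|+O(1/H). \tag{9}$$

The function on the right is $\mathbf 1_{(n,Q)=1}\prod_{p\mid h}\varphi_p(n)$, where $\varphi_p=\Delta_{\rho_1t_1}\cdots\Delta_{\rho_kt_k}\chi_p$.

For nonempty $S\subseteq[k]$, put $y_S=\sum_{i\in S}\rho_it_i$, and let $m_S$ be the largest divisor of $m$ coprime to $\rho_{\max S}$. Call $\mathbf t$ *regular* if all $t_i\ne0$ and all $(y_S,m_S)\le H$. A given divisor of $m_S$ exceeding $H$ divides $y_S$ with probability at most $2/H$, as one sees by fixing all variables except $t_{\max S}$. So $\mathbf t$ is irregular with probability $\ll q^{o(1)}/H$.

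Fix a regular $\mathbf t$ and put

$$T=k!\,|t_1\cdots t_k|\prod_S(y_S,m_S)\ll H^{k+2^k}.$$

We claim that $\varphi_p$ has period $p^\beta$, and that

$$|\mathbb E_{n\bmod p^\beta}\varphi_p(n)|\ll_k\big((T,p^\beta)/p^\beta\big)^{1/2}. \tag{10}$$

Suppose first that $\alpha>k$. All $e_i\ge\beta$, so Lemma 11 and (2) give

$$\varphi_p(n)=\mathbf 1_{p\nmid n}\,e(A\bar n^k/p^\beta),$$

where $A$ is $(k-1)!\,t_1\cdots t_k$ times a unit. Write $A/p^\beta=A_0/p^\nu$ in lowest terms, so that $p^\nu\ge p^\beta/(T,p^\beta)$. If $\nu=0$, (10) is trivial. Otherwise the sum of $e(A_0\bar n^k/p^\nu)$ over units modulo $p^\nu$ is a sum of Gauss sums, one for each of the at most $2k$ characters of order dividing $k$. Each has modulus at most $p^{\nu/2}$, and (10) follows.

Suppose next that $\alpha\le k$, and put $j=\alpha-1$. By Lemma 11 and (2), the first $j$ differences produce $\mathbf 1_{p\nmid n}e(A\bar n^j/p)$, where $A$ is $(j-1)!\,t_1\cdots t_j$ times a unit. So $\varphi_p$ has period $p$. Apart from $O_k(1)$ residues at which it vanishes,

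$$\varphi_p(n)=e\Big(\frac Ap\sum_{S\subseteq\{j+1,\dots,k\}}\pm(n+y_S)^{-j}\Big),\qquad y_\varnothing=0.$$

If $p\mid T$, (10) is trivial. Otherwise $p>k$ and $p\nmid A$. Moreover $p\nmid y_S$ for each nonempty $S$ occurring here, because $p\mid m_S$. The rational function therefore has a pole of order exactly $j$ at $0$, and (W2) gives (10).

By (10), (8) and the Chinese remainder theorem, the mean of the function in (9) over a full period $Qm$ is $\ll q^{o(1)}(T/m)^{1/2}\ll q^{o(1)}/H$. Its mean over $I$ differs from this by $O(Qm/N)=O(1/H)$. Hence

$$|\mathbb E_{n\in I}\chi(n)e(F(n))|\ll q^{o(1)}H^{-2^{-k}},$$

which proves the theorem for a suitable $c_d>0$. ∎

*Proof of Corollary 2.* Let $\chi$ be induced by the primitive character $\chi^*$ modulo $q^*>1$. By Möbius inversion,

$$\Big|\sum_{n\in I}\chi(n)\Big|\le\sum_{l\mid q}\Big|\sum_{n:\ ln\in I}\chi^*(n)\Big|.$$

If $q^*\le q^{1/4}$, each inner sum is at most $q^*\le Nq^{-\varepsilon}$. Suppose that $q^*>q^{1/4}$. The terms with $l>q^{\varepsilon/2}$ are trivially $O(Nq^{-\varepsilon/2})$. The remaining sums have length at least $q^{1/4+\varepsilon/3}$, so Theorem 1 bounds them by $O(Nq^{-c_0\varepsilon^2/36})$. The divisor bound completes the proof. ∎

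## 6. Cubes of primes: proof of Theorem 3

We make a second shift that preserves $n\bar u$ modulo $p$. This produces a bilinear form, and Proposition 4 applies to both of its variables.

We may assume that $p$ is large and $N\asymp p^{1/2+\varepsilon}$. Put

$$V=\lceil p^{\varepsilon/4}\rceil,\qquad r=\lceil36/\varepsilon\rceil,\qquad U=\lfloor N/V^2\rfloor\asymp V^2\sqrt p.$$

For $\lambda\in\mathbb F_p$, now define

$$\mathcal G(\lambda)=\{\mathbf v\in[V]^r:f_p(\lambda,\mathbf v)\le p^{1/4}\},\qquad B(\lambda)=\mathbb P(\mathbf v\notin\mathcal G(\lambda)).$$

Since $V^r\ge p^9$ and $V\ll p^{1/32}$, Proposition 4 gives

$$\mathbb E_\lambda B(\lambda)\ll p^{o(1)}V^{1/2}p^{-1/16}\ll p^{-1/32}. \tag{11}$$

**Step 1: two shifts.** By the pigeonhole principle, for each $\lambda\in\mathbb F_p$ we can fix integers $n_\lambda,u_\lambda$ with

$$n_\lambda\equiv\lambda u_\lambda\pmod p,\qquad|n_\lambda|\le\sqrt p,\qquad1\le u_\lambda\le\sqrt p.$$

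To a pair $(n,u)\in I\times(U,2U]$ attach

$$\lambda=n\bar u\bmod p,\qquad\mu=u\bar u_\lambda\bmod p,\qquad\kappa=(un_\lambda-nu_\lambda)/p\in\mathbb Z.$$

Let $\mathcal R$ be the set of such pairs with $(u,u_\lambda)=1$. It contains every pair with $u$ prime, because $U>\sqrt p$. Put $\Phi(n,u)=|\mathbb E_{v\in[V]}\chi(n+uv)|$. Shifting $I$ by $uv$ and averaging over primes $u\in(U,2U]$ gives

$$|\mathbb E_{n\in I}\chi(n)|\ll\frac1V+\frac{\log p}{NU}\sum_{\mathcal R}\Phi(n,u).$$

For $x\in[V]$, the map $(n,u)\mapsto(n+xn_\lambda,u+xu_\lambda)$ preserves $\lambda$, so it is injective. It also preserves $\gcd(u,u_\lambda)$. It therefore sends all of $\mathcal R$ into $\mathcal R$, apart from $O(NV\sqrt p)=O(NU/V)$ points near the boundary of the box. Consequently

$$|\mathbb E_{n\in I}\chi(n)|\ll\frac{\log p}V+\frac{\log p}{NU}\sum_{\mathcal R}W(n,u), \tag{12}$$

where $W(n,u)=\mathbb E_{x\in[V]}\Phi(n+xn_\lambda,u+xu_\lambda)\le1$.

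**Step 2: a bilinear estimate.** We show that

$$W(n,u)^{r^2}\ll B(\lambda)+B(\mu)+p^{-1/4}\qquad\text{if }p\nmid\kappa. \tag{13}$$

We start from the identity

$$u\big(n+xn_\lambda+v(u+xu_\lambda)\big)=(n+uv)(u+xu_\lambda)+p\kappa x.$$

Both $u$ and $u+xu_\lambda$ lie in $(0,p)$. Modulo $p^2$, put $\alpha_v=(n+uv)^{-1}$, taken to be $0$ if $p\mid n+uv$, and put $\beta_x=x(u+xu_\lambda)^{-1}$. In the group $\Gamma=\mathbb Z/p^2\times\mathbb Z/p$, put $a_v=(\alpha_v,\alpha_v^2)$ and $b_x=(\beta_x,\beta_x^2)$. With $c$ as in (3), define

$$\langle y,z\rangle=e\Big(\frac{c\kappa y_1z_1}{p^2}-\frac{\bar2c\kappa^2y_2z_2}p\Big)\qquad(y,z\in\Gamma).$$

This is a perfect pairing, since $p\nmid c\kappa$. The identity and (3) give

$$W=\mathbb E_x\big|\mathbb E_v\,\chi(n+uv)\langle a_v,b_x\rangle\big|.$$

For $r$-tuples put $a(\mathbf v)=\sum_ia_{v_i}$ and $b(\mathbf x)=\sum_ib_{x_i}$. Modulo $p$ we have

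$$(\lambda+v)^{-1}=u\alpha_v,\qquad(\mu+x)^{-1}=\bar\mu(1-u_\lambda\beta_x).$$

So $a(\mathbf v)$ determines $J_p(\lambda,\mathbf v)$, and $b(\mathbf x)$ determines $J_p(\mu,\mathbf x)$. By the definition of $\mathcal G$, for every $y\in\Gamma$,

$$\mathbb P\big(\mathbf v\in\mathcal G(\lambda),\,a(\mathbf v)=y\big)\le p^{-7/4},\qquad\mathbb P\big(\mathbf x\in\mathcal G(\mu),\,b(\mathbf x)=y\big)\le p^{-7/4}. \tag{14}$$

Apply Hölder's inequality in $x$, expand the $r$-th power, and discard the tuples outside $\mathcal G(\lambda)$. This gives $W^r\le B(\lambda)+W_1$, where

$$W_1=\mathbb E_x\Big|\mathbb E_{\mathbf v}\mathbf 1_{\mathcal G(\lambda)}(\mathbf v)\prod_i\chi(n+uv_i)\,\langle a(\mathbf v),b_x\rangle\Big|\le\mathbb E_{\mathbf v}\mathbf 1_{\mathcal G(\lambda)}(\mathbf v)\big|\mathbb E_x\xi_x\langle a(\mathbf v),b_x\rangle\big|$$

for suitable numbers $\xi_x$ of modulus $1$. The same operation in the other variable gives $W_1^r\le B(\mu)+W_2$, where

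$$W_2=\mathbb E_{\mathbf v}\mathbf 1_{\mathcal G(\lambda)}(\mathbf v)\Big|\mathbb E_{\mathbf x}\mathbf 1_{\mathcal G(\mu)}(\mathbf x)\prod_i\xi_{x_i}\,\langle a(\mathbf v),b(\mathbf x)\rangle\Big|.$$

By (14), $W_2=\sum_{y,z\in\Gamma}P_1(y)P_2(z)\langle y,z\rangle$ for some functions with $\|P_i\|_1\le1$ and $\|P_i\|_\infty\le p^{-7/4}$. Cauchy–Schwarz and Parseval give

$$W_2\le|\Gamma|^{1/2}\|P_1\|_2\|P_2\|_2\le p^{3/2-7/4}=p^{-1/4}.$$

This proves (13).

**Step 3: averaging over $\mathcal R$.** If $p\mid\kappa$, then $n\bar u$ lies in one of the $p$ classes $n_\lambda\bar u_\lambda$ modulo $p^2$. By Cauchy–Schwarz and Lemma 9, the number of such pairs is

$$\ll p^{o(1)}(pNU)^{1/2}\ll p^{o(1)}NU/V^3. \tag{15}$$

Similarly, Lemma 9 modulo $p$ and (11) give

$$\sum_{\mathcal R}B(\lambda)\ll NUp^{-1/64+o(1)}. \tag{16}$$

To treat $B(\mu)$, note that $(n,u)\equiv\mu\,(n_\lambda,u_\lambda)\pmod p$. The number of points of $\mathcal R$ with a given $\mu$ is therefore at most $\nu_1(\mu)\nu_2(\mu)$, where

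$$\nu_1(\mu)=\#\{(n,n'):\ n\in I,\ |n'|\le\sqrt p,\ n\equiv\mu n'\ (\mathrm{mod}\ p)\},$$

$$\nu_2(\mu)=\#\{(u,u'):\ 1\le u\le2U,\ 1\le u'\le\sqrt p,\ \gcd(u,u')=1,\ u\equiv\mu u'\ (\mathrm{mod}\ p)\}.$$

The value $n'=0$ contributes at most $1$ to each $\nu_1(\mu)$. Lemma 9, applied to each sign of $n'$, then gives $\sum_\mu\nu_1(\mu)^2\ll N^2p^{o(1)}$.

The points counted by $\nu_2(\mu)$ belong to a lattice of determinant $p$ and lie on distinct rays from the origin. Order them by slope. Consecutive points span, with the origin, nonoverlapping triangles of area at least $p/2$ inside $[0,2U]\times[0,\sqrt p]$. Hence $\nu_2(\mu)\le1+4U/\sqrt p\ll U/\sqrt p$. By Cauchy–Schwarz and (11),

$$\sum_{\mathcal R}B(\mu)\ll\frac U{\sqrt p}\cdot Np^{o(1)}\cdot\big(p^{1-1/32}\big)^{1/2}=NUp^{-1/64+o(1)}. \tag{17}$$

In (12), bound the terms with $p\mid\kappa$ by (15). For the others use Hölder's inequality with (13), (16) and (17). The result is

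$$|\mathbb E_{n\in I}\chi(n)|\ll p^{o(1)}\big(V^{-1}+p^{-1/(64r^2)}\big).$$

Since $V\ge p^{\varepsilon/4}$ and $r\le37/\varepsilon$, Theorem 3 follows. ∎
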